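\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\jac}{jac}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{Terminal valuations and the Nash problem for excellent schemes}
\author{Claude}
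\date{Autonomous unpublished manuscript}

\begin{abstract}
De Fernex and Docampo proved that terminal valuations over a variety of characteristic zero are Nash valuations. We prove this for every integral excellent scheme with a dualizing complex, allowing mixed characteristic and imperfect residue fields, and without using resolution of singularities. In mixed characteristic, the discrete valuation ring on which an arc is defined varies with the arc. The conclusion extends to all divisors of discrepancy less than one over a minimal model. We deduce that the Nash map is bijective for every normal excellent surface singularity, and we determine the irreducible components of the Greenberg scheme of a normal arithmetic surface.
\end{abstract}

\maketitle

\section{Introduction}

Nash observed that the arcs through the singular locus of a complex variety $X$ form finitely many irreducible families, and that each family determines a divisorial valuation which is visible on every resolution \cite{Nas95}. These are the \emph{Nash valuations}, and their inclusion in the set of essential valuations is the \emph{Nash map}. The map is bijective for complex surfaces \cite{FdBPP12} and for toric varieties \cite{IK03}, and it can fail to be so in every dimension at least three \cite{IK03,dF13,JK13}.

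The main general source of Nash valuations is a theorem of de Fernex and Docampo \cite{dFD16}. A \emph{minimal model} over $X$ is a projective birational morphism $Y\to X$ with $Y$ normal and terminal and $K_Y$ relatively nef. The valuations given by the exceptional prime divisors of minimal models are called \emph{terminal}. The theorem says that, for varieties of characteristic zero, they are Nash valuations. An analogue for pairs was proved in \cite{BdlB+24}, and further Nash valuations were found for torus actions of complexity one \cite{BLM} and for some terminal threefolds \cite{Che,Lin}. In positive characteristic the proof in \cite{dFD16} is obstructed, as its authors explain, by inseparability and wild ramification. An approach to surfaces by lifting to characteristic zero is proposed, but not completed, in \cite{Nob}.

Minimal models make sense far beyond varieties. For instance, every excellent surface has a minimal resolution \cite{Lip78}, and one can ask whether arcs detect its exceptional curves when the surface is a model of a curve over $\Z_p$. In this paper we treat the problem for excellent schemes.

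We first have to say what the arcs are. In residue characteristic $p>0$, an arc on a scheme $X$ will be a morphism $\Spec B\to X$, where $B$ is any complete discrete valuation ring with perfect residue field of characteristic $p$, equipped with a uniformizer $t$. The ring $B$ is recorded by the expansion $p=\sum [c_i]t^i$, and the $c_i$ are among the coordinates of the arc. In this way the arcs of a given residue characteristic form a scheme $X_\infty$ with a projection $\pi_X\colon X_\infty\to X$. For a variety over a perfect field we recover the usual arc space, up to homeomorphism. Every divisor $E$ over $X$ determines an irreducible closed set $N_E\subset X_\infty$, and $\ord_E$ is a \emph{Nash valuation} if $N_E$ is an irreducible component of $\pi_X^{-1}(X_\sing)$. The details are in \S\ref{s:nash}.

Our main result is the following, where $a(E,Y)$ denotes the discrepancy.

\begin{thm}\label{t:main}
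Let $X$ be an integral excellent scheme with a dualizing complex. Then every terminal valuation over $X$ is a Nash valuation.

More generally, let $Y\to X$ be a projective birational morphism with $Y$ normal and canonical and $K_Y$ relatively nef. Let $Z\subsetneq X$ be closed, and let $\mu\ge0$ be the infimum of $a(F,Y)$ over the divisors $F$ over $X$ with center in $Z$. If $E$ has center in $Z$ and
\[
a(E,Y)<1+\mu,
\]
then $N_E$ is an irreducible component of $\pi_X^{-1}(Z)$.
\end{thm}

The dualizing complex is what gives a meaning to $K_Y$. There is no hypothesis on the characteristic, the dimension or the residue fields, and no resolution is assumed to exist. For normal surfaces we obtain a complete answer.

\begin{cor}\label{c:surf}
Let $X$ be the spectrum of a normal excellent local domain of dimension two whose closed point $x$ is singular, and let $E_1,\dots,E_r$ be the exceptional curves of the minimal resolution. Then $N_{E_1},\dots,N_{E_r}$ are distinct, and they are exactly the irreducible components of $\pi_X^{-1}(x)$ that do not consist of arcs contained in $x$. If the residue field of $x$ is perfect, there are no other components.
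\end{cor}

Components made of arcs contained in the singular locus already occur for varieties of positive characteristic, where they are left out in the definition of the Nash map \cite{IK03}. So the corollary says that the Nash map is bijective. It also shows that the bound in Theorem~\ref{t:main} is optimal: here $\mu=0$, and blowing up a closed point of $E_1$ gives a divisor of discrepancy one whose valuation is not a Nash valuation.

The unramified arcs lead to a classical object, the Greenberg scheme $\Gr(X)$, which parametrizes the integral points of a scheme over a complete discrete valuation ring \cite{Gre61}.

\begin{cor}\label{c:green}
Let $X$ be an integral scheme, flat and of finite type over a complete discrete valuation ring with perfect residue field of positive characteristic. Let $Y\to X$ be a minimal model. Then the components of multiplicity one of the special fiber of $Y$ determine distinct irreducible components of $\Gr(X)$. If $X$ is normal of relative dimension one and $Y$ is its minimal resolution, then all irreducible components of $\Gr(X)$ arise in this way.
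\end{cor}

When $X$ itself is terminal, we can take $Y=X$ and $Z=X_\sing$ in Theorem~\ref{t:main}, and then $\mu>0$. Hence every divisor over $X_\sing$ of discrepancy at most one gives a Nash valuation. For complex threefolds this is Conjecture~A of \cite{Lin}, known for type $cA/r$ by \cite{Che}. The condition $a(E,X)<1+\mu$ appears in \cite{JK13} as a criterion for a divisor to be essential. We do not claim a converse to Theorem~\ref{t:main} in dimension three or more.

Minimal models are not known to exist in our generality. We deduce Theorem~\ref{t:main} from a statement that does not involve them.

\begin{thm}\label{t:forms}
Let $X$ and $Z$ be as in Theorem~\ref{t:main}. Let $\omega$ be a nonzero rational $m$-canonical form on $X$, with $m\ge1$, such that $\ord_F(\omega)\ge0$ for every divisor $F$ over $X$. Let $E$ be a divisor with center in $Z$. If $N_E$ is not an irreducible component of $\pi_X^{-1}(Z)$, then some divisor $F$ with center in $Z$ satisfies
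\[
\ord_F(\omega)\le\ord_E(\omega)-m.
\]
\end{thm}

\subsection{Outline of the proof}

As in \cite{LJ80,Reg06,FdBPP12,dFD16}, we start from a wedge, that is, a one-parameter deformation of the generic arc $\alpha_E$ of $N_E$. The generic fiber of the wedge is an open disc. It meets the zeros and poles of $\omega$ at finitely many points, which collide at the origin in the special fiber. Points of this kind are the returns of \cite{FdBPP12}.

We do not resolve the wedge or study its ramification. Instead we complete $X$, project it to the spectrum of a regular ring $P$, and count parameters. The count is modeled on the change of variables formula \cite{DL99}: the jet on $P$ of an arc that lifts to a regular model with Jacobian of order $e$ depends on $e$ fewer parameters than a free jet. By interpolation, the jets of order $N$ at $r+1$ points of the disc determine the jet of order $(r+1)N$ of $\alpha_E$. One parameter is lost in passing to the special fiber. Since $\alpha_E$ is generic, the order of the Jacobian along $E$ must exceed the sum of its orders at the $r+1$ points.

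In mixed characteristic the points of the disc can have residue characteristic zero while the wedge is parametrized by a field $C$ of characteristic $p$, so their jets are not algebraic functions of the coordinates of the wedge. Their residue fields are untilts of $C$ in the sense of Fargues and Fontaine \cite{FF18}. We therefore measure a jet by the number of elements needed to generate, topologically, a subfield of $C$ over which it is defined. Imperfect residue fields contribute infinitely many further parameters in general, and we absorb all but finitely many of their directions into a trivially valued ground field.

\section{Notation and conventions}\label{s:conv}

Schemes are separated, and $X_\sing$ is the non-regular locus. A \emph{divisor} $E$ over an integral excellent scheme $X$ is given by a discrete valuation ring $R_E$ of the function field $K(X)$ that is essentially of finite type over $X$. Its residue field is $\kappa_E$. We use freely the dimension formula, and Zariski's criterion: a valuation dominating an excellent local domain $T$ of positive dimension comes from a divisor if and only if its residue field has transcendence degree $\dim T-1$ over that of $T$.

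A dualizing complex on $X$ determines a canonical sheaf on every normal birational model, and all these sheaves have the same generic stalk. A \emph{rational $m$-canonical form} $\omega$ is an element of the $m$-th tensor power of this stalk, so $\ord_E(\omega)$ is defined for every $E$. If $Y\to X$ is proper and birational, with $Y$ normal and $K_Y$ $\Q$-Cartier, then
\begin{equation}\label{eq:disc}
\ord_E(\omega)=m\,a(E,Y)+\ord_E(\operatorname{div}_Y\omega).
\end{equation}

The letter $p$ denotes a prime number or zero, and is the residue characteristic of the arcs under consideration. When we study a divisor $E$, it is the characteristic of $\kappa_E$. If $p=0$ we fix a field of constants $k_0$, which may be $\Q$ or any field over which $X$ is defined. All homomorphisms and derivations are then $k_0$-linear, a \emph{$p$-basis} means a transcendence basis over $k_0$, and the \emph{Cohen ring} of a field means the field itself.

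Let $\Lambda$ be a Cohen ring of a field $\kappa$ of characteristic $p$, and let $U\subset\Lambda$ lift a $p$-basis. We recall the \emph{lifting property} (cf.\ \cite[\S\S26, 29]{Mat86}): if a ring $D$ is complete with respect to an ideal $I$ containing $p$, then a homomorphism $\kappa\to D/I$ has a unique lift $\Lambda\to D$ taking prescribed compatible values on $U$.

\section{The Nash problem}\label{s:nash}

\subsection{Arc space}

If $p>0$, a \emph{perfect ring} is an $\mathbb F_p$-algebra $S$ with bijective Frobenius. We write $W(S)$ for its ring of Witt vectors and $[b]$ for the Teichm\"uller lift. If $p=0$, we call every $k_0$-algebra perfect, and set $W(S)=S$ and $[b]=b$.

For $S$ perfect, an \emph{$S$-disc} is a quotient
\[
B=W(S)[[t]]/(p-g),\qquad g\in tW(S)[[t]],
\]
where $g=0$ if $p=0$. For $p>0$ the sequence $t,\,p-g$ is regular. It follows in all cases that $t$ is a nonzerodivisor in $B$, that $B$ is $t$-adically complete, and that $B/tB=S$. Thus each $b\in B$ has a unique expansion $\sum_{i\ge0}[b_i]t^i$. We call the $b_i$ its \emph{coefficients}.

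Let $p>0$, and let $c_i$ be the coefficients of $p$. Then $p-\sum[c_i]t^i$ is the product of $p-g$ and a series with constant term $1$, so it generates the same ideal. Hence $S$-discs correspond to sequences $(c_i)_{i\ge1}$ in $S$, the zero sequence giving $S[[t]]$. By the universal property of Witt vectors, every ring $B$ that is complete with respect to a nonzerodivisor $t$ and has $B/tB=S$ is an $S$-disc. This parametrization of discrete valuation rings is a variant of the one by Eisenstein polynomials used in mass formulas \cite{Ser78,Yas}.

An \emph{$S$-arc} on a scheme $X$ consists of an $S$-disc $B$ and a morphism $\Spec B\to X$. Discs and arcs can be base changed along homomorphisms of perfect rings. By functoriality, the coefficients of a sum or a product in a disc are universal polynomials in the coefficients of the two terms and of $p$ (and in their $p$-power roots, if $p>0$). So the arcs on $\Spec A$ are represented by a perfect ring: it is generated by symbols $b_i$, for $b\in A$ and $i\ge0$, subject to the relations saying that $b\mapsto\sum[b_i]t^i$ is a homomorphism. Inverting $b$ in $A$ amounts to inverting $b_0$. Gluing, we get the \emph{arc space} $X_\infty$ and the map $\pi_X\colon X_\infty\to X$ sending an arc to its \emph{center}, the image of $t=0$.

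If $X$ is a variety over $k_0$, this is the usual arc space. If $X$ is a variety over a perfect field $k$ of characteristic $p>0$, then $B=S[[t]]$ and $k$ maps into $\bigcap_j B^{p^j}=S$. So $X_\infty$ is the perfection of the usual arc space, and has the same topological space.

\subsection{Nash valuations}

Let $R$ be a regular local ring whose residue field $\kappa$ has characteristic $p$. By \emph{coordinates} on $R$ we mean a regular system of parameters $z=(z_1,\dots,z_d)$ together with a lift $U\subset R$ of a $p$-basis of $\kappa$.

\begin{lem}\label{l:fiber}
Let $S$ be a perfect $\kappa$-algebra. For any prescribed values of the coefficients of positive order of the coordinates, there is a unique $S$-arc $R\to B$ lifting $R\to\kappa\to S$ and having these coefficients.
\end{lem}

\begin{proof}
Let $\Lambda$ be a Cohen ring of $\kappa$, mapped to $\widehat R$ so that a lift of the $p$-basis goes to $U$. Then $\widehat R=\Lambda[[z]]/(p-g)$ for some $g\in(z)$, with $g=0$ if $p=0$. By the lifting property, the prescribed expansions define a homomorphism $\psi\colon\Lambda[[z]]\to W(S)[[t]]$. Since $\psi(g)$ is divisible by $t$, the ring $W(S)[[t]]/(p-\psi(g))$ is a disc, and it carries an arc as required.

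If $R\to B$ is any such arc, then the induced map $\Lambda[[z]]\to B$ is the reduction of $\psi$, again by the lifting property. So $p-\psi(g)$ vanishes in $B$. As above, it then generates the ideal defining $B$.
\end{proof}

Thus the arcs centered at the closed point of $\Spec R$ form an irreducible set. At its generic point, the coefficients of positive order of any system of coordinates are algebraically independent over $\kappa$.

For a divisor $E$ over $X$ we apply this to $R_E$. We write $\alpha_E$ both for the generic point so obtained and for its image in $X_\infty$, and we let $N_E\subset X_\infty$ be its closure. The order of vanishing along $\alpha_E$ is $\ord_E$. We call $\ord_E$ a \emph{Nash valuation} if $N_E$ is an irreducible component of $\pi_X^{-1}(X_\sing)$. For varieties of characteristic zero this agrees with \cite{dFD16}.

\subsection{Wedges and curve selection}

Let $C$ be a complete algebraically closed field of characteristic $p$, with a nontrivial non-archimedean absolute value that is trivial on $k_0$ if $p=0$. We denote its valuation ring by $\cO$, the maximal ideal by $\fm$, and the residue field by $K$. A \emph{wedge} is an $\cO$-arc, for some such $C$. Its \emph{special arc} and \emph{generic arc} are obtained by base change to $K$ and to $C$.

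\begin{eg}
Let $X=\Spec\Z_p[x,y]/(xy-p)$ and $0\ne s\in\fm$. The formulas $x=t$, $y=t-[s]$ define a wedge on the disc $W(\cO)[[t]]/(p-t(t-[s]))$. The order of $p$ is two on the special arc and one on the generic arc. Such degenerations are lost if the discrete valuation ring is kept fixed.
\end{eg}

The next lemma takes the place of Reguera's curve selection lemma \cite{Reg06}. It is easier because $\cO$ need not be Noetherian.

\begin{lem}\label{l:select}
Let $E$ be a divisor over $X$ with center $x$, and let $\beta\ne\alpha_E$ be a point of $X_\infty$ specializing to $\alpha_E$. Then there is a wedge $\cO_{X,x}\to B$ with special arc $\alpha_E$ whose generic arc $\beta'$ lies in the closure of $\beta$ and satisfies $\ord_{\beta'}(g)<\ord_E(g)$ for some nonzero $g\in\cO_{X,x}$.
\end{lem}

\begin{proof}
Let $D=\cO_{X,x}$. Write $R_E$ as the localization of $D'=D[g_1/g_0,\dots,g_r/g_0]$ at a prime $\fp$ of height one, with $g_j\in\fm_D$. Let $l=\ord_E(g_0)\ge1$, and let $g_{j,i}$ be the coefficients of $g_j$, viewed as functions on $(\Spec D)_\infty$.

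We claim that $\alpha_E$ has no proper generization at which all $g_{j,i}$ with $i<l$ vanish. On the locally closed set where these functions vanish and $g_{0,l}$ does not, $g_0$ is $t^l$ times a unit and divides each $g_j$. This identifies that set with the locus $\ord(g_0)=l$ in $(\Spec D')_\infty$. A generization of $\alpha_E$ in this locus is centered at a prime that is contained in $\fp$ and contains $g_0$, hence at $\fp$. As $\alpha_E$ is the generic arc with this center, the claim follows.

Choose a valuation ring $\cO'$ of the residue field of $\beta$ that dominates the local ring of $\overline{\{\beta\}}$ at $\alpha_E$. By the claim, the $g_{j,i}$ with $i<l$ generate a nonzero proper ideal $s\cO'$. Localizing $\cO'$ at $\sqrt{s\cO'}$ and dividing by $\bigcap_i s^i\cO'$ gives a valuation ring of rank one in which $s$ is a nonzero nonunit. Its closed point maps to $\alpha_E$, again by the claim. At its generic point some $g_j$ has order less than $l\le\ord_E(g_j)$. We take for $C$ the completed algebraic closure of its fraction field.
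\end{proof}

\section{Geometry of a wedge}\label{s:geom}

In this section $B$ is an $\cO$-disc, $\overline B$ is its base change to $K$, and $b\mapsto\bar b$ is the reduction map. An element $b$ is a unit if and only if $\bar b$ is. We assume that
\begin{equation}\label{eq:cases}
p=0\text{ in }B\qquad\text{or}\qquad p\ne0\text{ in }\overline B.
\end{equation}
In the first case $B=\cO[[t]]$. In the second case, let $d$ be the order of $p$ in $\overline B$, and let $0\ne s\in\fm$ divide $c_1,\dots,c_{d-1}$. As $W(\cO)$ is $(p,[s])$-adically complete, Weierstrass division shows that $B$ is free over $W(\cO)$ with basis $1,\dots,t^{d-1}$, and that $t^d\in(p,[s])B$. In both cases $B$ is $(t,[s])$-adically complete for every nonzero $s\in\fm$.

\subsection{Points}

For $p>0$ we use the following results of Fargues and Fontaine \cite[\S2.2 and Th\'eor\`eme~2.4.1]{FF18}.
\begin{enumerate}
\item[(F1)] An element of $W(\cO)$ whose image in $W(K)$ has finite order $d$ is a unit times a product of $d$ elements of the form $p-[\varpi]$ with $\varpi\in\fm$.
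\item[(F2)] For $\varpi\in\fm$, the ring $W(\cO)/(p-[\varpi])$ is the valuation ring of a complete algebraically closed field. Each of its elements is the class $b^\sharp$ of $[b]$ for some $b\in\cO$, and $|b^\sharp|=|b|$. The field is $C$ if $\varpi=0$, and has characteristic zero otherwise.
\end{enumerate}

A \emph{point} of $B$ is an ideal generated by an element $\tau=t-[a]$ with $a\in\fm$. For each point we fix such an $a$. The \emph{origin} is the point $(t)$. If $p>0$, then by (F1)
\[
\cO_a:=B/\tau B=W(\cO)\big/\big(p-\textstyle\sum[c_ia^i]\big)=W(\cO)/(\xi),\qquad \xi=p-[\varpi],
\]
for some $\varpi\in\fm$, which we also fix. If $p=0$, then $\cO_a=\cO$, and we put $\varpi=\xi=0$ and $b^\sharp=b$. Let $C_a=\Frac\cO_a$.

The element $\tau$ is a nonzerodivisor in $B$; for $p>0$ this holds because $\tau,\,p-\sum[c_i]t^i$ is a regular sequence in $W(\cO)[[t]]$. Therefore the $\tau$-adic completion $V$ of $B_{(\tau)}$ is a complete discrete valuation ring with uniformizer $\tau$ and residue field $C_a$. We denote its valuation by $v$. The maps $[\,\cdot\,]$ and $\sharp$ extend multiplicatively to a map $C\to V$ and a surjection $C\to C_a$.

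If $\tau$ divides $\tau'=t-[a']$, then the quotient reduces to $1$ and is a unit. So the generator of a point does not vanish at any other point.

\begin{lem}\label{l:zeros}
If $b\in B$ and $\bar b$ has finite order $l$, then $b$ is a unit times a product of $l$ elements $t-[a]$ with $a\in\fm$. In particular $b$ is a nonzerodivisor, and $l$ is the sum of the orders of $b$ at all points of $B$.
\end{lem}

\begin{proof}
For $B=\cO[[t]]$ this is Weierstrass preparation. In the other case, by induction, it suffices to find one factor when $l>0$. The norm of $b$ in $W(\cO)$ reduces to the norm of $\bar b$ in $W(K)$, a nonzero nonunit. By (F1) it is divisible by some $p-[\varpi]$. Let $\cO^\sharp=W(\cO)/(p-[\varpi])$.

Then $b$ is not a unit in the finite algebra $B\otimes_{W(\cO)}\Frac\cO^\sharp$. By (F2) and integrality, there is a $W(\cO)$-algebra map $\theta\colon B\to\cO^\sharp$ with $\theta(b)=0$. A power of $t$ lies in $(p,[s])B$, so $\theta(t)=a^\sharp$ for some $a\in\fm$. Thus $\theta$ factors through $\cO_a=W(\cO)/(\xi)$, and $p-[\varpi]$ divides $\xi$. Both reduce to $p$ in $W(K)$, so they generate the same ideal. Hence $\ker\theta=(t-[a])$.
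\end{proof}

\subsection{Fields of definition}

A subfield $L\subset C$ is \emph{admissible} if it is closed and algebraically closed. We write $\cO_L$ for its valuation ring and $\widetilde L\subset K$ for its residue field. To \emph{adjoin} elements to $L$ means to pass to the smallest admissible field containing $L$ and these elements.

Topological generation is badly behaved in several respects \cite{Tem}, but we need only one property. Suppose that $L$ is obtained by adjoining $d$ elements to a trivially valued admissible field $k_1$, and that $L$ is not trivially valued. Then
\begin{equation}\label{eq:abh}
\trdeg(\widetilde L/k_1)\le d-1.
\end{equation}
This is Abhyankar's inequality, since completion changes neither the residue field nor the value group.

Fix a point of $B$, and let $L$ be admissible and contain $a$ and $\varpi$. Then $L_a:=L^\sharp$ is a closed and algebraically closed subfield of $C_a$, and $L_a\cap\cO_a=\cO_L^\sharp=W(\cO_L)/(\xi)$. This is clear if $\varpi=0$, and follows from (F2) for $L$ otherwise. For $N\ge1$ let
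\[
\Sigma_N(L)=\Big\{\sum_{i<N}[b_i]\tau^i \ :\ b_i\in L\Big\}+\tau^NV\ \subset\ V.
\]
If $w\in\Sigma_N(L)\cap\tau^jV$ with $j<N$, then $b_0=\dots=b_{j-1}=0$, so the residue of $w/\tau^j$ lies in $L_a$. Any given element of $\Sigma_N(L)$ lies in $\Sigma_{N+1}(L')$ for some $L'$ obtained by adjoining one element to $L$.

\begin{lem}\label{l:ring}
If $\xi\in\Sigma_N(L)$, then $\Sigma_N(L)$ is a subring of $V$ containing the image of $W(\cO_L)[[t]]$.
\end{lem}

\begin{proof}
Let $W_L\subset V$ be the subring generated by $W(\cO_L)$ and $[L]$. Each of its elements has the form $[b]+\xi w$ with $b\in L$ and $w\in W_L$. By hypothesis $\xi\in\tau W_L[\tau]+\tau^NV$. So each element of $W_L[\tau]$ is congruent modulo $\tau^N$ to $[b]+\tau w'$ with $w'\in W_L[\tau]$. Iterating gives $\Sigma_N(L)=W_L[\tau]+\tau^NV$. The last assertion follows by Weierstrass division by $\tau^N$ in $W(\cO_L)[[t]]$.
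\end{proof}

A homomorphism from a ring to $V$, or to $V/\tau^{N'}V$ with $N'\ge N$, is \emph{defined over $L$ to order $N$} if $a,\varpi\in L$ and both $\xi$ and the image lie in $\Sigma_N(L)$. This property persists when $L$ is enlarged.

\begin{lem}\label{l:interp}
Let $(\tau_0),\dots,(\tau_r)$ be distinct points and let $b\in B$. Suppose that at each of these points $a,\varpi\in L$ and $b,\xi\in\Sigma_N(L)$. Put $M=(r+1)N$, list the $\tau_i$ with each repeated $N$ times, and let $Q_j$ be the product of the first $j$ terms. Then
\[
b\equiv\sum_{j<M}[b_j]Q_j \pmod{Q_MB}
\]
for some $b_j\in\cO_L$. In particular, the first $M$ coefficients of $\bar b$ lie in $\widetilde L$.
\end{lem}

\begin{proof}
Suppose that $b-\sum_{i<j}[b_i]Q_i=Q_jb'$ with $b_i\in\cO_L$, $b'\in B$ and $j<M$. Consider the point generated by $Q_{j+1}/Q_j$. There both $Q_jb'$ and $Q_j$ lie in $\Sigma_N(L)$ by Lemma~\ref{l:ring}, and $Q_j$ has order less than $N$. Comparing leading terms shows that the residue of $b'$ lies in $L_a\cap\cO_a$. It is therefore $b_j^\sharp$ for some $b_j\in\cO_L$, and the induction continues. Finally, $\overline{Q_j}=t^j$.
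\end{proof}

\section{Counting parameters}\label{s:count}

Throughout this section $A$ is a complete Noetherian local domain of dimension $n\ge1$ with residue field $k$, and $E$ is a divisor over $\Spec A$ centered at the closed point. We fix a wedge $\Phi\colon A\to B$ with special arc $\alpha_E$.

The map $A\to\overline B$ is injective, so \eqref{eq:cases} holds. By Lemma~\ref{l:zeros}, each point of $B$ gives an embedding $A\subset V$ and hence a valuation $v$ on $\Frac A$. Summing over the points, we have
\begin{equation}\label{eq:sum}
\ord_E(h)=\sum v(h)\qquad\text{for }0\ne h\in\Frac A.
\end{equation}

\subsection{Regular models}

By the theorems of Cohen and Gabber \cite[Expos\'e~VI]{ILO14}, $A$ is finite over a subring $P=\Lambda[[x_1,\dots,x_d]]$ such that $\Frac A$ is separable over $\Frac P$. Here $\Lambda$ is $k$ if $A$ contains a field, and a Cohen ring of $k$ otherwise. Fix a lift $U\subset\Lambda$ of a $p$-basis of $k$. For a finite subset $J\subset U$ we put
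\[
\nu=n+|J|.
\]
If $k$ is perfect of positive characteristic, or if $k=k_0$, then $U$ is empty and $\nu=n$.

A \emph{regular model} is a regular local ring $R$, essentially of finite type over $P$, with $P\subset R\subset\Frac A$. It is a localization of a complete intersection $P[y_1,\dots,y_l]/(G_1,\dots,G_l)$. The determinant $\jac_R=\det(\partial G_i/\partial y_j)$ is nonzero. It generates the Fitting ideal of $\Omega_{R/P}$, and its divisor is the relative canonical divisor of $R$ over $P$. If $R'$ is a local ring of the blow-up of $\fm_R$, with exceptional equation $z$, then up to a unit
\begin{equation}\label{eq:blow}
\jac_{R'}=z^{\dim R-1}\jac_R.
\end{equation}

Let $\kappa$ be the residue field of a regular model $R$, and let $\fp=\fm_R\cap P$. Put $\eta=1$ if $p$ is a unit in $R$, and $\eta=0$ otherwise. Put $\epsilon=1$ if $p\notin\fm_R^2$, and $\epsilon=0$ otherwise. The ring $P/\fp$ is finite over a subring $P'=\Lambda'[[w_1,\dots,w_\rho]]$, where $\Lambda'=\Lambda$ if $\eta=1$ and $\Lambda'=k$ if $\eta=0$. Let $w_{\rho+1},\dots,w_\sigma$ be a transcendence basis of $\kappa$ over $\Frac P'$. Then $\kappa$ is finite over $\kappa'=(\Frac P')(w_{\rho+1},\dots,w_\sigma)$, and the dimension formula gives
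\begin{equation}\label{eq:dim}
\sigma+\eta+\dim R=n.
\end{equation}

We use a variant of the special derivations of \cite[Appendix~A]{dFEM11}. A derivation $\delta$ from $R$ to a $\kappa$-vector space is \emph{$J$-special} if it vanishes on $U\smallsetminus J$ and $\delta(P)$ is contained in an $\fm_P$-adically separated $P$-submodule. By the Leibniz rule, $P\cap\ker\delta$ is then closed in $P$.

\begin{lem}\label{l:test}
For every sufficiently large finite set $J\subset U$, there are $\nu-\epsilon$ elements of $R$ such that every $J$-special derivation vanishing on them is zero.
\end{lem}

We call these \emph{test elements}.

\begin{proof}
A derivation $\delta$ to a $\kappa$-vector space kills $p$ and $\fm_R^2$. Hence its vanishing on $\dim R-(\epsilon-\eta)$ suitable regular parameters forces it to factor through $\kappa$. By \eqref{eq:dim}, it remains to find $\sigma+|J|$ elements that test the $J$-special derivations factoring through $\kappa$.

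If $\kappa$ has characteristic zero, take $J$ and $w_1,\dots,w_\sigma$. A $J$-special derivation $\delta$ vanishing on them kills $U$. It also kills $\Lambda$. This is clear if $p=0$. If $p>0$, then $\Lambda$ is generated modulo $p$ by $U$ and $p$-th powers, so the $\Lambda$-module generated by $\delta(\Lambda)$ is $p$-divisible. Being separated, it is zero. Now $\delta$ kills $P'$ by closedness, and $\kappa$ by separability.

If $\kappa$ has characteristic $p>0$, put $k_J=k^p(U\smallsetminus J)$ and
\[
\kappa'_J=\big(\Frac k_J[[w_1^p,\dots,w_\rho^p]]\big)(w_{\rho+1}^p,\dots,w_\sigma^p).
\]
By closedness, $\delta$ kills $\kappa'_J$. The $\kappa'_J$ form a directed family of subfields of finite index in $\kappa'$, with intersection $(\kappa')^p$. For such a family and a finite extension $\kappa/\kappa'$, one has $\dim\Omega_{\kappa/\kappa'_J}=\dim\Omega_{\kappa'/\kappa'_J}$ for all large $J$. These are the standard lemmas behind Nagata's Jacobian criterion; see \cite[\S30]{Mat86} and \cite[Tag~07P0]{Stacks}. The last dimension is $\sigma+|J|$, and we choose elements whose differentials form a basis of $\Omega_{\kappa/\kappa'_J}$.
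\end{proof}

The composite $\Lambda\to B\to B/tB=\cO$ embeds $k$ in $\cO$. Given $J$, let $k_1\subset C$ be the smallest admissible field containing $k$ and all the coefficients of $\Phi(u)$ for $u\in U\smallsetminus J$.

\subsection{The lower bound on the special arc}

The ring $R_E$ is a regular model. We write $\jac_E$ for $\jac_{R_E}$, and likewise for other divisors.

\begin{prop}\label{p:lower}
Let $e=\ord_E(\jac_E)$, and let $J$ be sufficiently large. Then $k_1$ is trivially valued, and so embeds in $K$. Moreover, let $M>2e$, and let $K_0\subset K$ be an algebraically closed field containing $k_1$ and the first $M$ coefficients of $\alpha_E(b)$ for all $b\in P$. Then
\[
\trdeg(K_0/k_1)\ge\nu M-|J|-1-e.
\]
\end{prop}

\begin{proof}
The extension $\kappa_E/k$ is finitely generated of transcendence degree $n-1$. For large $J$, the set $U\smallsetminus J$ can be completed to a $p$-basis of $\kappa_E$ by $n-1+|J|$ elements. This is clear if $p=0$. If $p>0$, Cartier's equality \cite[Theorem~26.10]{Mat86} says that $\Omega_k\otimes\kappa_E\to\Omega_{\kappa_E}$ has finite-dimensional cokernel and kernel, whose dimensions differ by $n-1$. It is then enough that the kernel lie in the span of the $du$ with $u\in J$.

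So $R_E$ has coordinates consisting of $U\smallsetminus J$ and $\nu$ further elements, one of which is a uniformizer. Their coefficients of positive order along $\alpha_E$ are algebraically independent over $\kappa_E$. In particular, a nonzero polynomial over $k$ in the coefficients of positive order of the $\Phi(u)$, $u\in U\smallsetminus J$, is a unit of $\cO$. Thus $k_1$ is trivially valued. It also follows that a field $K_1\subset K$ containing $k_1$ and the first $M$ coefficients of all elements of $\alpha_E(R_E)$ satisfies
\[
\trdeg(K_1/k_1)\ge(n-1)+\nu(M-1)=\nu M-|J|-1.
\]
It remains to find such a field with $K_0\subset K_1$ and $\trdeg(K_1/K_0)\le e$.

Truncating the expansion of $p$ in $\overline B$ at order $M$ defines a $K_0$-disc $B_0$. Its base change $B'$ to $K$ satisfies $B'/t^M=\overline B/t^M$, and $\alpha_E$ maps $P$ into the subring $B_0/t^M$. Present $R_E$ as a localization of $P[y_1,\dots,y_l]/(G_1,\dots,G_l)$. Lift the images of the $G_i$ to a system $G'$ of polynomials over $B_0$, and lift $\alpha_E(y)$ modulo $t^M$ to a vector $b\in(B')^l$. Then $G'(b)\equiv0$ modulo $t^M$, and the Jacobian determinant of $G'$ at $b$ has order $e$. By Hensel's lemma there is $b_0\in(B')^l$ with
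\[
G'(b_0)=0,\qquad b_0\equiv b\pmod{t^{M-e}}.
\]
The Jacobian matrix $H$ at $b_0$ again has determinant of order $e$, so the entries of $b_0$ are algebraic over $\Frac B_0$. A finite extension of this complete discretely valued field inside $\Frac B'$ has ramification index and residue degree one, and is trivial. Hence $b_0\in B_0^l$.

Taylor's formula gives $H(b-b_0)\equiv0$ modulo $t^M$. Write $H=H_1\operatorname{diag}(t^{f_i})H_2$ with $H_1,H_2$ invertible over $B_0$ and $\sum f_i=e$. The $i$-th entry of $H_2(b-b_0)$ is divisible by $t^{M-f_i}$, so these entries have at most $e$ nonzero coefficients of order less than $M$ in total. Let $K_1$ be the algebraic closure of the field that they generate over $K_0$. The elements of $\overline B/t^M$ with coefficients in $K_1$ form a subring that contains the inverse of any unit it contains. It contains the images of $P$ and of $y$, hence the image of $R_E$.
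\end{proof}

\subsection{The upper bound at a point}

We say that a point of $B$ \emph{dominates} a regular model $R$ if the embedding $\Frac A\subset\Frac V$ restricts to a local homomorphism $\gamma\colon R\to V$.

\begin{prop}\label{p:upper}
Suppose that a point of $B$ dominates $R$. Let $e=v(\jac_R)$, let $N>2e$, and let $J$ be as in Lemma~\ref{l:test}. By adjoining at most
\[
\nu N-\dim R-e+1
\]
elements to any admissible field containing $k_1$, we can obtain a field over which $P\to V$ is defined to order $N$. If the point is the origin, then $\nu N-\dim R-e-|J|$ elements suffice.
\end{prop}

\begin{proof}
We enlarge the given field in steps, always calling it $L$. For $j=1,\dots,N$ we construct a homomorphism $\gamma_j\colon R\to V/\tau^NV$ that agrees with $\gamma$ on $P$, is congruent to $\gamma$ modulo $\tau^{N-e}$, and is defined over $L$ to order $j$.

\smallskip
\emph{Order one.} We take $\gamma_1=\gamma$, and have to arrange that the image of $\kappa$ in $C_a$ lies in $L_a$. Adjoin $\varpi$, which is zero unless $\eta=1$, and preimages under $\sharp$ of $w_1,\dots,w_\sigma$. If the point is not the origin, adjoin also $a$ and preimages under $\sharp$ of the residues of the elements of $J$.

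We check that $\Lambda$ maps into $L_a$. At the origin its image is $k$. At another point, $U$ maps into $L_a$: for $u\notin J$ this follows from Lemma~\ref{l:ring}, as $\Phi(u)$ comes from $W(\cO_L)[[t]]$. If $p=0$ we are done, because $\Lambda$ is algebraic over $k_0(U)$. If $p>0$, let $I=t\cO_a$, an ideal containing $p$. An element $\lambda\in\Lambda$ with class $\lambda_0\in k$ is congruent to $\lambda_0^\sharp\in L_a$ modulo $I$, so $\lambda^{p^i}\in L_a+I^i$. Modulo $p^i$, every element of $\Lambda$ is a $\Z[U]$-linear combination of $p^i$-th powers. So $\Lambda$ maps into $\bigcap_i(L_a+I^i)$, which is $L_a$ because $L_a$ is closed.

By continuity $P'$ maps into $L_a$. So does $\kappa'$, and so does $\kappa$ since $L_a$ is algebraically closed. By \eqref{eq:dim}, we have adjoined at most $n-\dim R$ elements at the origin, and at most $\nu-\dim R+1$ elsewhere.

\smallskip
\emph{The obstruction at order $j+1$.} Suppose that $\gamma_j$ has been constructed, with $1\le j<N$. We first arrange that $\xi\in\Sigma_{j+1}(L)$. If $\epsilon=1$, we adjoin one element for this. If $\epsilon=0$, it holds already. Indeed, $\xi=p$ then lies in $\fm_R^2$, so modulo $\tau^N$ it is a sum of products of two elements of $\Sigma_j(L)\cap\tau V$. Hence
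\[
\xi\in\tau^2\Sigma_j(L)+\tau^{j+1}V\subset\Sigma_{j+1}(L).
\]

Now $\Sigma_{j+1}(L)$ is a ring, and $\Sigma_j(L)=\Sigma_{j+1}(L)+\tau^jV$. As $2j\ge j+1$, the map induced by $\gamma_j$,
\[
\delta\colon R\longrightarrow\Sigma_j(L)/\Sigma_{j+1}(L)\cong C_a/L_a,
\]
is a derivation, where $R$ acts through $\kappa\subset L_a$. It kills $U\smallsetminus J$ by Lemma~\ref{l:ring}. Lemma~\ref{l:interp}, applied to our single point and to the order $j$, shows that $\delta(P)$ lies in the image of $\cO_a$. This image is $\fm_P$-adically separated because $L_a$ is closed. Thus $\delta$ is $J$-special.

By Lemma~\ref{l:test}, $\gamma_j$ is defined over $L$ to order $j+1$ as soon as it sends the $\nu-\epsilon$ test elements into $\Sigma_{j+1}(L)$. The same criterion applies after $L$ is enlarged, and after $\gamma_j$ is replaced by a homomorphism that agrees with it on $P$ and modulo $\tau^j$.

\smallskip
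\emph{The gain from the Jacobian.} Write $\Omega_{R/P}\otimes_RV=\bigoplus_iV/\tau^{f_i}V$, so that $\sum f_i=e$. Let $d_j$ be the number of indices with $f_i\ge N-j$. Then $\sum_{j=1}^{N-1}d_j=e$. If $d_j=0$, put $\gamma_{j+1}=\gamma_j$.

If $d_j>0$, then $j\ge N-e$. The ideal $\tau^jV/\tau^NV$ has square zero, and $\gamma$ and $\gamma_j$ give it the same $R$-module structure. So $\gamma_j+\partial$ is a homomorphism for every $P$-derivation $\partial\colon R\to\tau^jV/\tau^NV$. By the decomposition above, the reductions of these derivations modulo $\tau^{j+1}$ form a $C_a$-vector space of dimension $d_j$. They vanish on $P$, so they are $J$-special, and evaluation at the test elements is injective on this space. Hence there are $d_j$ test elements on which their values can be prescribed arbitrarily. Choose $\partial$ so that $\gamma_{j+1}=\gamma_j+\partial$ sends these $d_j$ elements into $\Sigma_{j+1}(L)$.

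In either case, adjoin one element for each of the other test elements, to bring its image into $\Sigma_{j+1}(L)$. Then $\gamma_{j+1}$ is defined over $L$ to order $j+1$, at the cost of at most $\epsilon+(\nu-\epsilon-d_j)=\nu-d_j$ elements. The steps $j=1,\dots,N-1$ together cost at most $\nu(N-1)-e$ elements. Adding the cost of order one gives the stated bounds.
\end{proof}

\subsection{Comparison of the two bounds}

\begin{thm}\label{t:ineq}
Let $v_0,\dots,v_r$ be the valuations at distinct points of $B$, the first being the origin. Assume that $r\ge1$ and that each $v_i$ is nontrivial on $\Frac A$. Then $v_i=q_i\ord_{F_i}$ on $\Frac A$, for divisors $F_i$ over $\Spec A$ and integers $q_i\ge1$, and
\[
\ord_E(\jac_E)\ge1+\sum_{i=0}^rq_i\ord_{F_i}(\jac_{F_i}).
\]
\end{thm}

\begin{proof}
Let $R_i$ be any regular model dominated by the $i$-th point, for instance the localization of $P$ at the center of $v_i$. Since $v_i$ is nontrivial on $\Frac P$, we have $\dim R_i\ge1$. Put $e_i=v_i(\jac_{R_i})$ and $e=\ord_E(\jac_E)$. We claim that
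\begin{equation}\label{eq:key}
e\ge1+\sum_{i=0}^re_i.
\end{equation}

Choose $J$ large enough for $E$ and for all the $R_i$. Choose $N>2\max(e,e_0,\dots,e_r)$, and put $M=(r+1)N$. Starting from $k_1$, apply Proposition~\ref{p:upper} at each point in turn. This yields a field $L$ over which $P$ is defined to order $N$ at all $r+1$ points, and the number of elements adjoined is at most
\[
(\nu N-1-e_0-|J|)+\sum_{i=1}^r(\nu N-e_i)=\nu M-|J|-1-\sum_{i=0}^re_i.
\]
The field $L$ contains the nonzero element $a\in\fm$ attached to the second point, so it is not trivially valued. By \eqref{eq:abh},
\[
\trdeg(\widetilde L/k_1)\le\nu M-|J|-2-\sum_{i=0}^re_i.
\]
By Lemma~\ref{l:interp}, the algebraically closed field $\widetilde L$ contains the first $M$ coefficients of $\alpha_E(b)$ for all $b\in P$. So Proposition~\ref{p:lower} gives $\trdeg(\widetilde L/k_1)\ge\nu M-|J|-1-e$. This proves \eqref{eq:key}.

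Now start from the localization of $P$ at the center of $v_i$, and repeatedly blow up the maximal ideal and localize at the center of $v_i$. By \eqref{eq:blow}, $e_i$ increases at each step where the ring has dimension at least two. By \eqref{eq:key}, we must reach a discrete valuation ring. Its integral closure in $\Frac A$ is finite over it, and the valuation ring of $v_i$ is a localization of this closure. Thus $v_i=q_i\ord_{F_i}$ for a divisor $F_i$. Finally, apply \eqref{eq:key} with $R_i=R_{F_i}$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

\begin{proof}[Proof of Theorem~\ref{t:forms}]
By assumption, $\alpha_E$ has a proper generization in $\pi_X^{-1}(Z)$. Let $D$ be the local ring of $X$ at the center of $E$. Lemma~\ref{l:select} gives a wedge $\Phi\colon D\to B$ with special arc $\alpha_E$ and with generic arc centered in $Z$. It also gives a nonzero $g\in D$ with $v_0(g)<\ord_E(g)$, where $v_0$ is the valuation at the origin. Condition \eqref{eq:cases} holds because $D\to\overline B$ is injective.

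The ideal $\fm_D$ maps into $(t,[s])$ for some nonzero $s\in\fm$, so $\Phi$ extends to $\widehat D$. By Lemma~\ref{l:extend}, $E$ extends to a divisor over $A=\widehat D/\fa$, where $\fa$ is a minimal prime. The two valuation rings have the same completion, hence the same generic arc, and we keep the name $E$. The kernel of $\widehat D\to\overline B$ is $\fa$. As $\widehat D$ is reduced, each $b\in\fa$ is annihilated by some $b'\notin\fa$, and $\Phi(b')$ is a nonzerodivisor by Lemma~\ref{l:zeros}. So $\Phi$ factors through $A$, and we are in the setting of \S\ref{s:count}.

The form $\omega$ pulls back to a rational $m$-canonical form on $\Spec A$ with the same order along $E$. The dualizing complex of the local ring $A$ is unique up to shift and isomorphism, so we can compute canonical divisors relative to $P$. Hence there is $h=h_1/h_2$, with $h_1,h_2\in A$ nonzero, such that
\[
\ord_G(\omega)=\ord_G(h)+m\ord_G(\jac_G)
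\]
for every divisor $G$ over $\Spec A$.

Let $v_0,\dots,v_r$ be the valuations at the origin and at the other zeros of $\Phi(gh_1h_2)$. We have $r\ge1$ by \eqref{eq:sum}, because $v_0(g)<\ord_E(g)$. All the $v_i$ are nontrivial on $\Frac A$; for $v_0$ this holds because its center on $X$ lies in $Z$. By Theorem~\ref{t:ineq} and \eqref{eq:sum},
\[
\ord_E(\omega)\ \ge\ m+\sum_{i=0}^r\big(v_i(h)+m\,v_i(\jac_{F_i})\big)\ =\ m+\sum_{i=0}^rq_i\ord_{F_i}(\omega).
\]
By Lemma~\ref{l:descend}, every term of the last sum is nonnegative. By the same lemma, $F_0$ restricts to a divisor $F$ over $X$ with $\ord_{F_0}(\omega)\ge\ord_F(\omega)$. The center of $F$ is the center of $v_0$, which lies in $Z$, and $\ord_E(\omega)\ge m+\ord_F(\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We may replace $X$ by an affine neighborhood of the center of $E$, since this does not decrease $\mu$. Then $Y$ is the blow-up of an ideal, so it carries an effective Cartier divisor $H$ with $-H$ ample. For rational $\lambda>0$, the divisor $K_Y-\lambda H$ is ample. For $m$ sufficiently divisible, choose a section of $m(K_Y-\lambda H)$ that does not vanish at the center of $E$ on $Y$. Regard it as an $m$-canonical form $\omega$ with effective divisor on $Y$. By \eqref{eq:disc},
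\[
\ord_F(\omega)\ge m\,a(F,Y)\ge0\quad\text{for all }F,\qquad
\ord_E(\omega)=m\big(a(E,Y)+\lambda\ord_E(H)\big).
\]
For small $\lambda$ we get $\ord_E(\omega)<m+m\mu\le m+\ord_F(\omega)$ for every $F$ with center in $Z$. Theorem~\ref{t:forms} now gives the second assertion.

For the first, let $E$ be an exceptional prime divisor on a minimal model $Y$, so that $a(E,Y)=0$. For small $\lambda$ the form above has $\ord_E(\omega)<m$. If $X$ were regular at the center of $E$, then $\omega$ would have no poles there, and \eqref{eq:disc} would give $\ord_E(\omega)\ge m\,a(E,X)\ge m$. So the center lies in $X_\sing$, and we apply the second assertion with $Z=X_\sing$.
\end{proof}

\section{Surfaces and Greenberg schemes}

To see that no components are missed in dimension two, we need to move arcs on a regular scheme.

\begin{lem}\label{l:move}
Let $R$ be a regular local ring with residue field $\kappa$ of characteristic $p$, and let $\fp$ be a prime containing $p$ with $\dim R/\fp=1$. Then every arc centered at the closed point is a specialization of an arc centered at $\fp$.
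\end{lem}

\begin{proof}
We may assume that the arc is a $K$-arc with $K$ algebraically closed. As in Lemma~\ref{l:fiber}, write $\widehat R=\Lambda[[z]]/(p-g)$ and describe the arc by a homomorphism $\psi\colon\Lambda[[z]]\to W(K)[[t]]$. The ring $\widehat R/\fp\widehat R$ is a one-dimensional quotient of $\kappa[[z]]$. Normalizing a branch of its extension to $K[[z]]$ gives a local homomorphism $\widehat R\to K[[s]]$ that maps $\Lambda$ to the constants and whose kernel meets $R$ in $\fp$. Let $\zeta_i$ be the image of $z_i$.

Let $C$ be the completed algebraic closure of $K((s))$. Define $\Psi\colon\Lambda[[z]]\to W(\cO)[[t]]$ to be $\psi$ on $\Lambda$ and to send $z_i$ to $\psi(z_i)+[\zeta_i]$. If $p>0$, the constant term of $\Psi(g)$ maps to zero both in $\cO$ and in $W(K)$. It therefore equals $pw$ with $1-w$ a unit. Hence $W(\cO)[[t]]/(p-\Psi(g))$ is an $\cO$-disc, which is also true if $p=0$. The resulting wedge has the given special arc, and its generic arc is centered at $\fp$.
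\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:surf}]
Completing $X$ changes neither $\pi_X^{-1}(x)$ nor the exceptional curves of the minimal resolution $Y$. So we may assume that $X$ has a dualizing complex. Then $Y$ is a minimal model over $X$ (see \cite[Chapter~2]{Kol13}). By Theorem~\ref{t:main}, the $N_{E_i}$ are irreducible components of $\pi_X^{-1}(x)$. They are distinct because their generic points define distinct valuations.

An arc that is centered at $x$ but not contained in $x$ lifts to $Y$, by the valuative criterion of properness. The lift is centered on some $E_i$, so the arc belongs to $N_{E_i}$ by Lemmas~\ref{l:fiber} and~\ref{l:move}. If the residue field of $x$ is perfect, then a closed point of $E_1$ is \'etale over $x$. In that case the arcs contained in $x$ also lift to $Y$, after an extension of their residue field, and the same argument applies to them.
\end{proof}

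\begin{proof}[Proof of Corollary~\ref{c:green}]
Let $T$ be the base ring, with uniformizer $\rho$ and residue field $k$. For a perfect $k$-algebra $S$ put $T_S=W(S)\widehat\otimes_{W(k)}T$. If $X$ is affine, the $S$-points of $\Gr(X)$ are the $T_S$-points of $X$.

Let $X_\infty^1\subset X_\infty$ be the open set where $\rho$ has order one. For an $S$-arc in this set, the natural map $T_S\to B$ is an isomorphism. Conversely, every generator $t=\sum_{i\ge1}[t_i]\rho^i$ of $\rho T_S$ makes $T_S$ into a disc. Hence $X_\infty^1$ is the perfection of
\[
\Gr(X)\times\Spec k[t_1^{\pm1},t_2,t_3,\dots],
\]
and its irreducible components correspond to those of $\Gr(X)$.

Let $Z$ be the special fiber of $X$, so that $\pi_X^{-1}(Z)=X_\infty$. By Theorem~\ref{t:main}, each component $E$ of the special fiber of $Y$ gives an irreducible component $N_E$ of $X_\infty$. It meets $X_\infty^1$ exactly when $\ord_E(\rho)=1$. This proves the first assertion. If $X$ is normal of relative dimension one, then $Y\to X$ is an isomorphism on generic fibers, so every arc in $X_\infty^1$ lifts to the regular surface $Y$. By Lemmas~\ref{l:fiber} and~\ref{l:move}, it lies in one of these sets $N_E$.
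\end{proof}

\appendix

\section{Divisors and completion}

Let $D$ be an excellent local domain. We compare divisors over $D$ with divisors over $\widehat D$, without assuming that a resolution exists.

\begin{lem}\label{l:extend}
A divisor $E$ centered at the closed point of $\Spec D$ extends to a divisor over $\widehat D/\fa$, for some minimal prime $\fa$, whose valuation ring has the same completion as $R_E$.
\end{lem}

\begin{proof}
The Noetherian ring $R_E\otimes_D\widehat D$ agrees with $R_E$ modulo every power of $\fm_D$. So it has a unique prime over the maximal ideal of $R_E$, and the localization there is a discrete valuation ring with the same completion as $R_E$. Its fraction field is a localization of $\widehat D$, necessarily at a minimal prime.
\end{proof}

\begin{lem}\label{l:descend}
Assume that $D$ has a dualizing complex, and let $\omega$ be a nonzero rational $m$-canonical form with nonnegative order along every divisor over $D$. Let $G$ be a divisor over $A=\widehat D/\fa$, where $\fa$ is a minimal prime. Then $\ord_G(\omega)\ge0$. If $\ord_G$ is nontrivial on $\Frac D$, then it restricts to a multiple of $\ord_F$ for a divisor $F$ over $D$, and $\ord_G(\omega)\ge\ord_F(\omega)$.
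\end{lem}

\begin{proof}
Let $R=R_G\cap\Frac D$. We first show that, if $R$ is not a field, it is the ring of a divisor. Let $T$ be the localization of the normalization of $D$ at the center of $R$, and let $T'$ be the localization of $T\otimes_D\widehat D$ at the center of $G$. The map $T\to T'$ is regular, both rings are excellent normal domains, and $G$ is a divisor over $T'$. By Lemma~\ref{l:extend}, $\ord_G$ extends to a divisorial valuation $v$ over the domain $\widehat{T'}$.

Choose a complete regular local subring $Q\subset\widehat T$, with the same residue field, over which $\widehat T$ is finite. The closed fiber of $\widehat T\to\widehat{T'}$ is geometrically regular, hence formally smooth, over this residue field. A complete Noetherian local algebra that is formally smooth over the residue field of a Noetherian local ring lifts to a flat complete Noetherian local algebra over that ring, uniquely up to isomorphism \cite[$0_{\mathrm{IV}}$, 19.7.2]{EGA}. Let $Q'$ be such a lift of the closed fiber over $Q$. By uniqueness over $\widehat T$, we have $Q'\otimes_Q\widehat T\cong\widehat{T'}$. So $\widehat{T'}$ is a finite extension of the regular ring $Q'$, and $v$ is divisorial over $Q'$ by Zariski's criterion.

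Let $Q=Q_0\subset Q_1\subset\cdots$ be obtained by repeatedly blowing up the maximal ideal and localizing at the center of $v$. Let $Q_j'$ be the localization of $Q_j\otimes_QQ'$ at the center of $v$. It is birational over $Q'$, and it is regular because it is flat over $Q_j$ with regular closed fiber. The Jacobian of $Q_j$ over $Q$ is also a Jacobian of $Q_j'$ over $Q'$. By the chain rule, its value is bounded by the value of the Jacobian over $Q'$ of the valuation ring of $v$ in $\Frac Q'$. By \eqref{eq:blow}, some $Q_j$ is therefore a discrete valuation ring.

It follows that the residue field of $v$ on $\Frac\widehat T$ has transcendence degree $\dim T-1$ over that of $T$. Since $T$ is dense in $\widehat T$, this is also the residue field of $R$. By Zariski's criterion, $R=R_F$ for a divisor $F$.

In both cases $R$ is regular and essentially of finite type over $D$. Let $R'$ be the localization of $R\otimes_D\widehat D$ at the center of $G$. It is a regular local ring with fraction field $\Frac A$, and by flat base change its canonical module is the pull-back of that of $R$. Write $\omega=b\,\omega_0^{m}$, where $\omega_0$ generates the canonical module of $R$; then $b\in R$ by hypothesis. As $R'$ is regular, $\ord_G(\omega_0)\ge0$. Hence $\ord_G(\omega)\ge\ord_G(b)\ge0$. If $R=R_F$, then $\ord_G(b)\ge\ord_F(b)=\ord_F(\omega)$.
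\end{proof}

\end{document}
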